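\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ap}{\operatorname{ap}}
\newcommand{\cobar}{\operatorname{\Omega}}
\newcommand{\cofrob}{\mathrm{co}\mathbf{Frob}}
\newcommand{\coseg}{\mathrm{co}\mathbf{Seg}}
\newcommand{\SD}{\mathbf{SD}}
\newcommand{\IBL}{\mathbf{IBL}}
\newcommand{\RGra}{\mathbf{RGra}}
\newcommand{\fieldk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
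\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Surfaces are Koszul dual to Sullivan diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Segal's properad of moduli spaces of surfaces with positive
boundary is Koszul dual, in all genera, to the properad of Sullivan diagrams
from string topology. We deduce that the properad of involutive Lie bialgebras
embeds in the properad of ribbon graphs, and that in each dimension at least
two, every universal identity between the string bracket and cobracket follows
from the four known ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is built around Theorem \ref{T:main}, which says that two
differential graded properads attached to surfaces are quasi-isomorphic. The
first, $\cobar(\coseg)$, is the cobar construction on the differential forms on
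Segal's moduli spaces \cite{Se} of surfaces with at least one input and one
output, taken relative to the rotations of the boundary circles. It is the
Koszul dual of the properad which governs topological conformal field theories
with positive boundary. The second, $\SD$, is finite dimensional in each arity
and genus. It is spanned by the generalized chord diagrams which index
operations in equivariant string topology \cite{CS,Su}. Both are defined in
Section \ref{S:properads}.

Our starting point is the work of Drummond-Cole, Terilla and Tradler
\cite{DTT}. They identified square zero elements of a Weyl algebra with
algebras over $\cobar(\cofrob)$, and conjectured that $\cobar(\cofrob)$
resolves the properad $\IBL$ of involutive Lie bialgebras. Campos, Merkulov and
Willwacher \cite{CMW} proved the conjecture by a computation with graph
complexes. The Frobenius properad remembers only the connected components of
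Segal's moduli spaces. Theorem \ref{T:main} determines the Koszul dual of the
moduli spaces themselves.

Here is an outline. Let $\Sigma$ be a cobordism and put $h=-\chi(\Sigma)$. The
isotopy classes of ways to cut $\Sigma$ into composable pieces span a chain
complex $B(\Sigma)$ with top degree $h$. The mapping class group acts on it.
Its invariant cochains form $\cobar(\cofrob)$, and its homotopy invariant
cochains form $\cobar(\coseg)$. Suppose that $\Sigma$ is obtained from its
inputs by attaching $h$ disjoint bands. Attaching the bands one at a time, in
all possible orders, gives a cycle of pants decompositions, much as a basis of a
vector space gives an apartment in a Tits building. Theorem \ref{T:ST} states
that, over the integers, these cycles generate all the homology of $B(\Sigma)$,
and that Sullivan diagrams supply the relations among them and all the higher
syzygies. The main theorem follows on taking homotopy invariants.

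The last two sections contain applications. In Section \ref{S:homology} we use
Hodge theory to show that $\cobar(\cofrob)\to\SD$ is injective on cohomology.
The source vanishes above degree $h$ and the target vanishes below degree $h$.
This gives a new proof of the theorem of \cite{CMW}, which extends to all finite
index subgroups of the mapping class group. It also shows that the map from
$\IBL$ to the ribbon graph properad of Merkulov and Willwacher is injective.
That map is called injective in the introduction of \cite{MW}, but we are not
aware of an earlier proof. In Section \ref{S:identities} we prove a converse to
the theorem of Chas and Sullivan \cite{CS} that string homology is an involutive
Lie bialgebra: in each dimension at least two there is a single closed manifold
on whose string homology $\IBL$ acts faithfully. In dimension two, any
hyperbolic surface will do. Thus the Goldman bracket and Turaev cobracket on
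such a surface satisfy only those identities which hold in every involutive Lie
bialgebra.

We draw on a number of earlier ideas. The model for a Koszul duality between
moduli spaces is Getzler's theorem in genus zero \cite{Ge}. Versions of the
complex of Sullivan diagrams appear in \cite{CG,TZ,M1,M2}. Such diagrams
describe the critical levels of harmonic functions, and the resulting cell
decompositions of moduli space \cite{GW,Bo} suggested Theorem \ref{T:ST}. Our
proof uses instead the contractibility of arc complexes \cite{Har,Hat}. Barazer
\cite{Bar} showed that an ordering of the vertices of a directed ribbon graph
determines an acyclic decomposition of the surface; our apartments are signed
sums of such decompositions. The link between Koszul duality and the
connectivity of complexes of splittings is exploited in \cite{GKR}. Hodge theory
is used to embed graph cohomology in the cohomology of moduli spaces in
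\cite{CGP}; see \cite{AWZ} for directed graphs. We follow \cite{V} for
properads. The main sign computation is deferred to Appendix \ref{A:signs}.

\section{Review of cobordisms and cuts}\label{S:cuts}

Here we set up two forms of the bar construction of a surface and compare them.
Throughout, $\fieldk$ is a field of characteristic zero.

A \emph{cobordism} is a compact oriented surface $\Sigma$ whose boundary circles
are divided into inputs and outputs, so that each component has at least one of
each. Its \emph{weight} is $h=h(\Sigma)=-\chi(\Sigma)$. Weight is additive
under gluing, and vanishes only for unions of cylinders. A connected cobordism
of genus $g$ with $m$ inputs and $n$ outputs has \emph{type} $(m,n,g)$ and
weight $2g-2+m+n$. Isotopies may move points along the boundary. We write
$G=G(\Sigma)$ for the group of isotopy classes of orientation preserving
diffeomorphisms which preserve each boundary circle.

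We use one standard fact without further comment. If $\Sigma$ is cut along
disjoint essential curves, then two systems of essential curves and arcs in the
resulting surface which are isotopic in $\Sigma$ are already isotopic there.
One sees this by taking geodesic representatives.

\begin{definition}
A \emph{cut} of $\Sigma$ is an isotopy class of a possibly empty family of
disjoint cooriented simple closed curves, which are essential, nonperipheral and
pairwise nonisotopic, such that each component of the cut surface is a cobordism
and the dual graph has no directed cycle. The components of positive weight are
the \emph{pieces} of the cut. They are partially ordered by directed paths.
\end{definition}

Let $B_k(\Sigma)$ be the abelian group generated by the expressions
$v_1\wedge\cdots\wedge v_k$, alternating in their entries, where
$v_1,\ldots,v_k$ are the pieces of a cut. The differential is a sum over the
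pairs $u<v$ with no piece strictly between them. Such a pair contributes
$$u\wedge v\wedge w_1\wedge\cdots\wedge w_{k-2}\longmapsto
(u\cup v)\wedge w_1\wedge\cdots\wedge w_{k-2},$$
where $u\cup v$ is obtained by erasing all the curves between $u$ and $v$.

A \emph{level} of $\Sigma$ is an isotopy class of ways to write $\Sigma$ as a
cobordism $A$ followed by a cobordism $A'$, with all the outputs of $A$ glued to
all the inputs of $A'$. We denote it by $A$, and we allow $A$ or $A'$ to have
weight zero. A \emph{factorization} of length $k$ is an isotopy class of ways to
write $\Sigma$ as a composite of $k$ cobordisms of positive weight. We record it
by its levels, as $[A_1<\cdots<A_k]$ with $A_k=\Sigma$. Discarding cylinders
shows that a factorization is the same thing as a cut together with an ordered
partition of its pieces into $k$ nonempty blocks, such that each curve leads
from an earlier block to a later one. Let $L_k(\Sigma)$ be freely generated by
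the factorizations of length $k$, with
$$\partial[A_1<\cdots<A_k]=\sum_{i=1}^{k-1}(-1)^{i-1}
[A_1<\cdots<\widehat{A_i}<\cdots<A_k].$$
Both $B(\Sigma)$ and $L(\Sigma)$ vanish above degree $h$. When $h=0$, both are
$\Z$ in degree zero.

Define $\ell:B(\Sigma)\to L(\Sigma)$ by sending $v_1\wedge\cdots\wedge v_k$ to
the sum, with the signs of the permutations, of the factorizations given by the
total orders on the pieces which extend the partial order.

\begin{lemma}\label{L:levels}
The map $\ell$ is an injective quasi-isomorphism. For any subgroup
$\Gamma\subset G$, it induces a quasi-isomorphism
$\hom_\Gamma(L(\Sigma),\fieldk)\to\hom_\Gamma(B(\Sigma),\fieldk)$.
\end{lemma}

\begin{proof}
Injectivity is clear. In $\partial\ell$, a term which merges two incomparable
consecutive pieces cancels against the term in which they come in the other
order. The remaining terms make up $\ell\partial$.

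Filter both complexes by the number of pieces. The associated graded complexes
are direct sums over cuts. Fix a cut, with set of pieces $Q$. Its summand in $L$
is spanned by the cells into which the hyperplanes $x_u=x_v$ divide the open
convex cone
$$\{x\in\R^Q: x_u<x_v\text{ whenever }u<v\},$$
and it computes the Borel--Moore homology of this cone. That homology is $\Z$,
generated by the signed sum of the chambers, which is the image of the cut under
$\ell$. This proves the first claim. The stabilizer of the cut acts on its two
summands through a finite group, so the same filtration proves the second.
\end{proof}

Each level $A$ gives a \emph{cutting map}
$$\rho_A:B(\Sigma)\to B(A)\otimes B(A').$$
A cut which contains the nonperipheral cooriented curves separating $A$ from
$A'$ is written with the pieces in $A$ first, and is sent to the tensor product
of its two restrictions. Other cuts go to zero. This is a chain map. On
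$L(\Sigma)$ we define $\rho_A$ by breaking a factorization at $A$ if $A$ has
weight zero or is one of its levels, and by zero otherwise. Then
$\rho_A\ell=(\ell\otimes\ell)\rho_A$.

\section{Sullivan diagrams}\label{S:diagrams}

In this section we compute the homology of $B(\Sigma)$.

\subsection{Polygons}

\begin{definition}
A \emph{polygon} in $\Sigma$ is an embedded closed disc which meets
$\partial\Sigma$ in $k\ge2$ disjoint intervals of its own boundary, all lying on
inputs. These are its \emph{feet}, and the other $k$ intervals of its boundary
are its \emph{sides}. A \emph{chord} is a polygon with two feet.

A \emph{diagram} is an isotopy class of a finite set $D$ of disjoint polygons,
such that every component of their complement contains an output. A regular
neighborhood of the union of $D$ and the inputs is a level $A(D)$. We call $D$ a
\emph{Sullivan diagram} if $A(D)=\Sigma$.
\end{definition}

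A polygon with $k$ feet contributes $k-1$ to the weight of $A(D)$. We give it
the odd degree $2k-3$. Let $K(\Sigma)$ be generated by the alternating
expressions $P_1\wedge\cdots\wedge P_r$, $r\ge0$, where $\{P_1,\ldots,P_r\}$ is
a diagram.

To \emph{split} a polygon $P$, choose a foot and a side not adjacent to it, and
slit $P$ along an arc running from that foot to that side. This leaves a polygon
$P'$ on the left of the arc and a polygon $P''$ on the right. Splitting takes
diagrams to diagrams and does not change $A(D)$. Let $\partial$ act on
$K(\Sigma)$ as the derivation of degree $-1$ with
$$\partial P=1\quad\text{if $P$ is a chord},\qquad
\partial P=\sum_{\text{splittings}}P'\wedge P''\quad\text{otherwise}.$$

\begin{proposition}\label{P:acyclic}
We have $\partial^2=0$, and $K(\Sigma)$ is acyclic if $h(\Sigma)>0$.
\end{proposition}

The proof uses the following theorem of Harer and Hatcher \cite{Har,Hat}. Let
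$F$ be a compact connected oriented surface with a finite nonempty set of marked
points, in its interior or on its boundary. The simplices of its \emph{arc
complex} are the systems of disjoint, essential, pairwise nonisotopic arcs
ending at marked points. If this complex is nonempty, then it is contractible,
unless $F$ is a disc or an annulus with all the marked points on one boundary
circle. For a disc with $k\ge3$ marked points, all on the boundary, it is a
sphere of dimension $k-4$.

\begin{proof}
Since $K$ takes disjoint unions to tensor products, we may assume that $\Sigma$
is connected and $h>0$. Collapse each input to a marked point, and let $E$ be
the augmented chain complex of the resulting arc complex. It is acyclic. We
regard it as the span of the arc systems in the exterior algebra on the set of
arcs, where each arc has degree one and boundary $1$. Give the interior of
$\Sigma$ a complete hyperbolic metric of finite area, and represent arcs by
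geodesics.

Let $\beta$ be an arc system. Call a component of its complement \emph{outer} if
it contains an output cusp, and \emph{inner} otherwise. The \emph{hull}
$H(\beta)$ is the complement of the outer regions. The \emph{frame} of $\beta$
consists of its arcs which border an outer region. The frame is the frontier of
the hull, and has the same outer regions as $\beta$, so the frame and the hull
determine one another. The systems with frame $\phi$ are obtained by adding to
$\phi$ an arbitrary arc system in each inner region of $\phi$.

Let $\nu(\beta)$ be the largest number of arcs in a system contained in
$H(\beta)$. Deleting an arc outside the frame does not change the hull. If $x$
is in the frame, then $H(\beta\setminus x)\subset H(\beta)\setminus x$. Any
system in the smaller hull can therefore be enlarged by $x$, and
$\nu(\beta\setminus x)<\nu(\beta)$. Hence $\nu$ defines a finite filtration of
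$E$. The associated graded complex is a direct sum over frames $\phi$. Up to a
shift, the summand of $\phi$ is the tensor product of the augmented chain
complexes of the arc complexes of its inner regions.

Every boundary circle of an inner region carries a marked point. So the summand
of $\phi$ is acyclic unless all the inner regions are ideal polygons, and then
its homology is $\Z$, in the top degree.

Frames of the latter kind correspond bijectively to diagrams. Indeed, each arc
of a frame borders an inner region on at most one side. The inner polygons
therefore have disjoint embedded closures, and we obtain a diagram by thickening
the remaining arcs to chords. Conversely, in a diagram the sides are essential,
and two sides are isotopic only if they belong to the same chord, since
otherwise some component of the complement would contain no output. So the sides
of a diagram form such a frame.

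In Lemma \ref{L:signs} we attach to each polygon $P$ a sum $\tau(P)$ of all its
triangulations, with coefficients $\pm1$, so that
$\partial\tau(P)=\sum\tau(P')\wedge\tau(P'')$ when $P$ has at least three feet.
For a chord, $\tau(P)$ is the corresponding arc. The map
$$K(\Sigma)\to E,\qquad
P_1\wedge\cdots\wedge P_r\mapsto\tau(P_1)\wedge\cdots\wedge\tau(P_r),$$
thus commutes with $\partial$. It sends each diagram to a cycle with
coefficients $\pm1$ in the summand of its frame, that is, to a generator of the
homology of that summand. In particular it is injective, so $\partial^2=0$. If
we filter $K(\Sigma)$ by degree, the map is a quasi-isomorphism on associated
graded complexes. Hence $K(\Sigma)$ is acyclic.
\end{proof}

\begin{definition}
The complex $S(\Sigma)$ is the quotient of $K(\Sigma)$ by the span of the
diagrams with $A(D)\ne\Sigma$.
\end{definition}

Thus $S(\Sigma)$ is spanned by the Sullivan diagrams, and its differential only
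splits polygons. A Sullivan diagram with $r$ polygons has degree $2h-r$. For
$h>0$, the complex lies in degrees $h,\ldots,2h-1$, and the diagrams of degree
$h$ are those made of chords alone.

\subsection{Cutting a diagram}

Let $D$ be a Sullivan diagram and $I$ a subset of its polygons. Then $I$ is a
Sullivan diagram in $A(I)$. The other polygons, with collars of their feet
removed, form a Sullivan diagram $D/I$ in $A(I)'$. Define
$$\rho_A:S(\Sigma)\to S(A)\otimes S(A'),\qquad
\rho_A(D)=\sum_{I:\,A(I)=A}\pm\, I\otimes D/I,$$
with the sign of the permutation which moves the polygons of $I$ to the front.

\begin{lemma}\label{L:cutting}
The map $\rho_A$ is a chain map.
\end{lemma}

\begin{proof}
A term of $\rho_A\partial D$ involves a splitting of a polygon $P$ and a subset
$I$. The terms in which $I$ contains both parts of $P$, or neither, make up
$\partial\rho_AD$. Suppose that $I$ contains just one part $Q$, and that $Q$
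spans the consecutive feet $i,i+1,\ldots,j$ of $P$. Exactly two splittings
produce $Q$. One runs from foot $i$ to the side after foot $j$, and the other
from foot $j$ to the side before foot $i$. The polygon $Q$ is the left part in
one case and the right part in the other. Once $Q$ is absorbed into $A$, the
feet $i$ and $j$ and the side of $Q$ which returns from $j$ to $i$ lie along one
interval in the boundary of $A$. In both cases the remaining part of $P$ is
isotopic in $A'$ to the polygon which has this whole interval as a foot. So the
two terms cancel.
\end{proof}

\subsection{Apartments}

Let $\widehat L(\Sigma)=\bigoplus_AL(A)$, summed over all levels. It has a basis
of chains $[A_1<\cdots<A_k]$, $k\ge0$, in which $A_k$ need not be $\Sigma$. We
give it the differential of $L$ with the additional term $i=k$. If $h>0$ it is
acyclic, because appending $\Sigma$ to the chains with $A_k\neq\Sigma$ is, up to
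sign, a contracting homotopy.

Define $\ap:K(\Sigma)\to\widehat L(\Sigma)$ on diagrams made of chords by
\begin{multline}\label{E:ap}
\ap(P_1\wedge\cdots\wedge P_r)=\\
\sum_{\sigma\in\mathbb S_r}\sgn(\sigma)
\bigl[A(P_{\sigma1})<A(P_{\sigma1},P_{\sigma2})<\cdots<A(P_1,\ldots,P_r)\bigr],
\end{multline}
and by zero on all other diagrams.

\begin{lemma}
The map $\ap$ is a chain map.
\end{lemma}

\begin{proof}
On diagrams made of chords, \eqref{E:ap} is the formula for barycentric
subdivision: the terms of the boundary with $i<r$ cancel in pairs, and those
with $i=r$ give $\ap\partial$. The only other case to check is that of a
triangle together with a set $R$ of chords. If $x,y,z$ are the chords along the
sides of the triangle, in counterclockwise order, we must show that $\ap$ kills
$$(x\wedge y+y\wedge z+z\wedge x)\wedge R.$$
Any two of $x,y,z$ span the same subsurface as the triangle. So a term of
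\eqref{E:ap} does not depend on which of them is attached second. Given the
first, the two choices for the second occur with opposite signs.
\end{proof}

\begin{theorem}\label{T:ST}
For every cobordism $\Sigma$ there is a unique chain map
$$\alpha:S(\Sigma)\to B(\Sigma)$$
with $\ell\alpha=\ap$. It is a quasi-isomorphism over $\Z$, and it commutes with
diffeomorphisms, disjoint unions and the cutting maps. In particular the
homology of $B(\Sigma)$ is concentrated in degree $h$, and $S(\Sigma)$ is a
resolution of it.
\end{theorem}

\begin{proof}
We first show, by induction on $h$, that the induced map
$\ap:S(\Sigma)\to L(\Sigma)$ is a quasi-isomorphism. This is trivial for $h=0$.
For $h>0$, filter $K(\Sigma)$ by the weight of $A(D)$, and $\widehat L(\Sigma)$
by the weight of $A_k$. The associated graded map of $\ap$ is the direct sum,
over all levels $A$, of the maps $\ap:S(A)\to L(A)$. By induction, $\ap$ is a
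quasi-isomorphism between the subcomplexes of weight less than $h$. It is also a
quasi-isomorphism between the whole complexes, since both are acyclic. Hence it
is one between the quotients $S(\Sigma)$ and $L(\Sigma)$.

The image of $S(\Sigma)$ consists of cycles of the top degree $h$. By Lemma
\ref{L:levels}, $\ell$ is an isomorphism on such cycles. So $\alpha$ exists, is
unique and natural, and is a quasi-isomorphism. By \eqref{E:ap}, $\ap$ commutes
with $\rho_A$, and it takes a disjoint union to the signed sum of the shuffles
of two factorizations. The same is true of $\ell$. Since $\ell$ and
$\ell\otimes\ell$ are injective, $\alpha$ commutes with cutting and with
disjoint unions.
\end{proof}

\section{Properads from surfaces}\label{S:properads}

\subsection{Preliminaries}

Let $C$ stand for $B$ or $S$. In either case $C$ takes disjoint unions to tensor
products and cylinders to $\Z$. The maps $\rho_A$ are coassociative, are
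compatible with disjoint unions, and are the identity if $A$ or $A'$ has weight
zero. Iterating them gives, for each cut $c$, a chain map
$$\rho_c:C(\Sigma)\to\bigotimes_vC(v),$$
where $v$ runs over the pieces. It does not depend on the order in which the
pieces are cut off, because two admissible orders differ by exchanges of
consecutive incomparable pieces. For a given $x$, we have $\rho_c(x)=0$ for all
but finitely many $c$.

For $\Sigma$ of type $(m,n,g)$ with numbered boundary circles, put
$$C^\vee(m,n,g)=\hom_G(C(\Sigma),\fieldk).$$
We grade this complex cohomologically. Let $t$ be a connected directed graph
without directed cycles, whose vertices $v$ carry elements $f_v$ of $C^\vee$ of
positive weight. We define their composite to be the function
\begin{equation}\label{E:composition}
x\longmapsto\sum_{(c,\varphi)}\Bigl(\bigotimes_vf_v\Bigr)(\rho_cx).
\end{equation}
The sum is over cuts $c$ and isomorphisms $\varphi$ from $t$ to the dual graph
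of $c$ which preserve genera and the numbering of the legs. Substituting graphs
into the vertices of $t$ corresponds to cutting the pieces further, so this
composition is associative. Thus $C^\vee$ is a dg properad, with the cylinder as
its unit.

There is a version with differential forms. Let $\cT(\Sigma)$ be the
Teichm\"uller space of hyperbolic metrics with geodesic boundary of any lengths,
or a point if $\Sigma$ is a cylinder. It is a contractible manifold on which $G$
acts properly. Writing $\cA$ for the real de Rham complex, put
$$C^{\mathrm{dR}}(m,n,g)=\hom_G\bigl(C(\Sigma),\cA(\cT(\Sigma))\bigr).$$
Cutting along geodesics gives smooth maps $\cT(\Sigma)\to\prod_v\cT(v)$, which
are strictly compatible with further cutting. Pulling back each term of
\eqref{E:composition} along these maps makes $C^{\mathrm{dR}}$ a dg properad.
For $\fieldk=\R$, the constant functions give a morphism
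$C^\vee\to C^{\mathrm{dR}}$.

\subsection{The properad $\cobar(\cofrob)$}\label{SS:frob}

Let $\mathbf 1_{m,n,g}\in B^\vee(m,n,g)$ be the function which is $1$ on the
empty cut and $0$ on the others. The composite of such elements along $t$ sends
a cut to the number of isomorphisms from $t$ to its dual graph, counted with
signs. Two cuts lie in the same $G$-orbit exactly when their dual graphs are
isomorphic, and every such isomorphism comes from $G$. Hence $B^\vee$ is freely
generated by the elements $\mathbf 1_{m,n,g}$ of positive weight, each of degree
one. The coboundary of $\mathbf 1_{m,n,g}$ is $1$ on every $u\wedge v$ with
$u<v$. A graph with two vertices and $k$ edges has $k!$ automorphisms, so
$$d\,\mathbf 1_{m,n,g}=\sum_t\frac1{k!}\,t,$$
summed over such graphs of type $(m,n,g)$. This is the presentation of
$\cobar(\cofrob)$ in \cite{DTT}, with the sign of the grading reversed. We
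identify
$$B^\vee=\cobar(\cofrob).$$

\subsection{The properad $\cobar(\coseg)$}

We define
$$\cobar(\coseg)=B^{\mathrm{dR}}.$$
To explain the name, choose a cut $c$ for each graph $t$. As a graded space,
$B^{\mathrm{dR}}$ is the sum over $t$ of the forms on the orbifold
$\cT(\Sigma)/\mathrm{Stab}(c)$, shifted by the number of vertices and twisted by
the sign of their permutations. Let $\mathcal M_v$ be Segal's moduli space of
surfaces of the type of $v$ with parametrized boundary. Then this orbifold has
the homotopy type of the quotient of $\prod_v\mathcal M_v$ by one circle for
each edge and leg of $t$, and by the automorphisms of $t$. The part of the
differential dual to $\partial$ is pullback along gluing. This is the cobar
construction with the tensor product along each edge taken over the circle, as
is appropriate since the cylinders in Segal's properad form a circle up to
homotopy.

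\subsection{The properad $\SD$}

We define $\SD=S^\vee$. Collapsing each input to a white vertex and each polygon
to a black vertex identifies the $G$-orbits of Sullivan diagrams with bipartite
ribbon graphs. So $\SD(m,n,g)$ is finite dimensional.

In the lowest degree $h$, all the polygons are chords. The orbits are then the
connected ribbon graphs of genus $g$ with $m$ numbered vertices and $n$ numbered
boundary components. Identify such a graph, with its edges ordered up to sign,
with the function which counts isomorphisms from it. Formula
\eqref{E:composition} then substitutes boundary components of one graph into
vertices of another and reattaches the edges in all ways which respect the
cyclic orders. Hence the parts of degree $h$ form the ribbon graph properad of
\cite{MW}, with edges of degree one. We denote it by $\RGra$.

\subsection{Koszul duality}

\begin{theorem}\label{T:main}
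The dg properads $\cobar(\coseg)$ and $\SD$ are quasi-isomorphic over $\R$. More
precisely, there is a commutative square of dg properads
$$\begin{array}{ccc}
\cobar(\cofrob)&\xrightarrow{\ \alpha^*\ }&\SD\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\cobar(\coseg)&\xrightarrow{\ \alpha^*\ }&S^{\mathrm{dR}}
\end{array}$$
in which the bottom and right maps are quasi-isomorphisms. The top map is
defined over $\Q$. It sends $\mathbf 1_{2,1,0}$ and $\mathbf 1_{1,2,0}$ to the
two ribbon graphs with one edge, and all the other generators to zero.
\end{theorem}

\begin{proof}
By Theorem \ref{T:ST}, $\alpha$ commutes with the maps $\rho_c$, so the
horizontal maps are morphisms of dg properads. The square clearly commutes. The
generators have degree one, and $\SD$ vanishes below degree $h$, which gives the
last assertion.

The complement of a Sullivan diagram is a collar of the outputs. A mapping class
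which preserves the diagram is therefore determined by its action on the sides,
and the stabilizer of the diagram is finite. Hence $S(\Sigma)\otimes\R$ is a
bounded complex of projective $\R G$-modules. Since $\R\to\cA(\cT(\Sigma))$ is a
quasi-isomorphism, so is the right map.

For the bottom map, by Theorem \ref{T:ST} it suffices to prove the following.
\begin{itemize}
\item[$(*)$] If a discrete group $\Gamma$ acts properly on a manifold $T$, then
$\cA^q(T)$ is an injective $\R\Gamma$-module.
\end{itemize}
Choose a smooth function $\psi$ on $T$ whose translates form a locally finite
partition of unity. The module of all functions $f:\Gamma\to\cA^q(T)$, with
$\Gamma$ acting on the source, is coinduced and hence injective. The equivariant
map $\omega\mapsto(\gamma\mapsto\gamma^{-1}\omega)$ into it has the equivariant
left inverse $f\mapsto\sum_\gamma\gamma(\psi f(\gamma))$. This proves $(*)$.
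\end{proof}

\begin{example}
In type $(2,2,0)$, the complex $\SD$ has dimensions $5$ and $4$ in degrees $2$
and $3$, and its differential has rank one. On the other side there are five
orbits of nonempty cuts, each with stabilizer $\Z$, and $G$ is free of rank two.
The cohomology has dimensions $5-1=4$ and $5-2=3$, as it should.

In type $(1,1,1)$, the only ribbon graph has a symmetry exchanging its two
edges, so it vanishes. This is involutivity. The only diagram with a triangle
survives in degree $3$. It corresponds to the class in
$H^1(\mathrm{Stab}(c))$ which counts Dehn twists about the two curves of a
nonempty cut $c$, and it does not come from $\cobar(\cofrob)$.
\end{example}

\section{The homology of $\cobar(\cofrob)$}\label{S:homology}

We now show that no cohomology is lost along the top map of Theorem
\ref{T:main}.

\begin{theorem}\label{T:split}
Let $\Sigma$ be a connected cobordism of positive weight, and let
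$\Gamma\subset G$ have finite index. Then
$$\alpha^*:\hom_\Gamma(B(\Sigma),\fieldk)\to\hom_\Gamma(S(\Sigma),\fieldk)$$
is injective on cohomology.
\end{theorem}

We recall the geometry which enters the proof. Regard the boundary circles as
punctures. Let $T$ be the corresponding Teichm\"uller space, and $\overline T$
the augmented Teichm\"uller space of marked stable curves. The group $G$ acts on
$\overline T$ by isometries of the Weil--Petersson metric, and the quotient is
the projective variety $\overline{M}_{g,m+n}$. For a multicurve $b$, let
$U_b\subset\overline T$ be the open set where only curves of $b$ are pinched,
and let $\Delta_b$ be generated by the Dehn twists about them. We use the
following facts.
\begin{enumerate}
\item The quotient $U_b/\Delta_b$ is a complex manifold, in which the loci where
the curves of $b$ are pinched form a normal crossings divisor. A point at which
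exactly $b$ is pinched has a neighborhood $U$ such that the $\gamma\in G$ with
$\gamma U\cap U\ne\emptyset$ form finitely many cosets of $\Delta_b$ \cite{HK}.
Taking $p$-th roots of local equations for the branches of the divisor gives
charts for the quotient of $U_b$ by the $p$-th powers of the twists; compare
\cite{HV}.
\item On a complex manifold with a normal crossings divisor, the inclusion of
the smooth forms with logarithmic poles into the smooth forms on the complement
is a quasi-isomorphism of complexes of fine sheaves \cite[3.1]{D}. Here the
logarithmic forms are locally generated by the smooth forms and the $dz_i/z_i$,
where $z_1\cdots z_j=0$ is the divisor. Taking invariants of finite groups gives
the same statement for orbifolds.
\item On a projective orbifold, holomorphic forms are closed, and their
conjugates map isomorphically to the cohomology of the Dolbeault complex
$(\cA^{0,*},\bar\partial)$. This is part of the Hodge theorem \cite{Bai}.
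\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T:split}]
Both complexes are finite dimensional and defined over $\Q$, so we may take
$\fieldk=\C$ and use complex valued forms. We shall prove that
\begin{equation}\label{E:constants}
\hom_\Gamma(L(\Sigma),\C)\to\hom_\Gamma(L(\Sigma),\cA(T))
\end{equation}
is injective on cohomology. This suffices. Indeed, by Theorem \ref{T:ST} and
$(*)$, the target maps quasi-isomorphically to $\hom_\Gamma(S(\Sigma),\cA(T))$.
The composite factors through $\ap^*=\alpha^*\ell^*$, and $\ell^*$ is a
quasi-isomorphism by Lemma \ref{L:levels}.

For a factorization $x$, let $c(x)$ be its multicurve and
$\Gamma_x\subset\Gamma$ its stabilizer. Put
$$Y_x=\Bigl(\bigcup_{b\supset c(x)}U_b\Bigr)\Big/\Gamma_x,\qquad
Z_x=\{\text{points where all of $c(x)$ is pinched}\}/\Gamma_x.$$
Choose $p$ so that $\Gamma$ contains all $p$-th powers. For $b\supset c(x)$ the
group $\Delta_b$ fixes $x$, so its $p$-th powers lie in $\Gamma_x$. By (1),
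$Y_x$ is a complex orbifold containing $T/\Gamma_x$ as the complement of a
normal crossings divisor. It is metrizable, being a quotient by isometries with
closed orbits. The subspace $Z_x$ is a connected suborbifold. As $\Gamma_x$ has
finite index in the stabilizer of $c(x)$ in $G$, this suborbifold is compact and
finite over $\overline M_{g,m+n}$, and hence projective.

Suppose that $y$ is obtained from $x$ by omitting levels. Then
$c(y)\subset c(x)$. Also $\Gamma_x\subset\Gamma_y$, since the levels of $x$ have
distinct weights. So there are holomorphic maps $Y_x\to Y_y$ and $Z_x\to Z_y$,
and the first is the identity in charts. Consider the complexes
\begin{align*}
F_0(x)&=\C,\\
F_1(x)&=\text{smooth forms on }T/\Gamma_x,\\
F_2(x)&=\text{smooth forms on $Y_x$ with logarithmic poles},\\
F_3(x)&=(\cA^{0,*}(Z_x),\bar\partial),\\
F_4(x)&=\text{conjugates of holomorphic forms on $Z_x$, with zero differential}.
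\end{align*}
Each has pullback maps $F_i(y)\to F_i(x)$ and is equivariant for $\Gamma$, with
$\Gamma_x$ acting trivially on $F_i(x)$. Let $\operatorname{Tot}F_i$ be the
complex of $\Gamma$-invariant elements of $\prod_xF_i(x)$, graded by form degree
plus the length of $x$, with the alternating sum of the pullbacks added to the
differential. Then \eqref{E:constants} is the map
$\operatorname{Tot}F_0\to\operatorname{Tot}F_1$. Filtering by length shows that
a natural map which is a quasi-isomorphism for each $x$ induces one on
$\operatorname{Tot}$.

There are natural chain maps
$$F_1\xleftarrow{\ \simeq\ }F_2\longrightarrow F_3
\xleftarrow{\ \simeq\ }F_4\longrightarrow F_0.$$
The two inclusions pointing left are quasi-isomorphisms by (2) and (3). The
second map takes the part of type $(0,*)$ of a logarithmic form, which has no
poles, and restricts it to $Z_x$. It is a chain map because
$(d\omega)^{0,*}=\bar\partial(\omega^{0,*})$. The last map is the projection to
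degree zero, where the only elements are the constants. All four maps are the
identity on constants. After applying $\operatorname{Tot}$ and passing to
cohomology, they give a left inverse to \eqref{E:constants}.
\end{proof}

Let $\IBL$ be the properad generated by an odd symmetric bracket
$\mu=\mathbf 1_{2,1,0}$ and cobracket $\delta=\mathbf 1_{1,2,0}$, subject to the
Jacobi, coJacobi, five term and involutivity relations. These relations are the
differentials of the four generators of $\cobar(\cofrob)$ of weight two
\cite{DTT}. The first statement below is the theorem of \cite{CMW}.

\begin{corollary}\label{C:embed}
The map $\cobar(\cofrob)\to\IBL$ is a quasi-isomorphism. The maps
$\IBL\to H(\SD)$ and $\IBL\to\RGra$ are injective.
\end{corollary}

\begin{proof}
Fix a type of weight $h>0$ and take $\Gamma=G$. Since $\SD$ vanishes below
degree $h$, Theorem \ref{T:split} shows that $\cobar(\cofrob)$ has cohomology
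only in its top degree $h$. In that degree it is spanned by trivalent graphs. In
degree $h-1$ it is spanned by graphs with one vertex of weight two and all other
vertices trivalent. So its cohomology is $\IBL$. This injects into $H^h(\SD)$,
which is the space of cocycles in $\RGra$.
\end{proof}

\begin{remark}
For any finite $G$-set $\Theta$, the same degree argument applied to the
stabilizers shows that $(B(\Sigma)\otimes\Q[\Theta])_G$ has homology only in
degree $h$. One may take for $\Theta$ the set of isomorphism classes of $r$-spin
structures on $\Sigma$, or of principal bundles with a given finite group. So
the Koszul property persists for surfaces with these structures.
\end{remark}

\section{Identities in string topology}\label{S:identities}

Let $M$ be an oriented manifold of dimension $N\ge2$, and let $V$ be the
equivariant homology $H^{S^1}_*(LM,M;\fieldk)$ of its free loop space relative
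to the constant loops, with degrees shifted by $N-3$ and read modulo two. Chas
and Sullivan \cite{CS} make $V$ an algebra over $\IBL$; see
\cite[Section 4]{CL} for the present conventions. On a transverse family of
loops, $\mu$ and $\delta$ are computed by passing to the locus where two strands
meet and reconnecting the strands there. For $N=2$, the span of the nontrivial
free homotopy classes is the Goldman--Turaev Lie bialgebra \cite{Go,Tu,Ch}, and
this is the only part of $V$ that we use.

An identity may involve disconnected composites, so we state the result for the
prop generated by $\IBL$.

\begin{theorem}\label{T:faithful}
Let $M$ be a connected oriented surface with nonabelian fundamental group, or an
oriented manifold of dimension $N\ge3$ having $\#^3(S^1\times S^{N-1})$ as a
connected summand. Then the prop of involutive Lie bialgebras acts faithfully on
$V$. That is, a linear combination of composites of $\mu$, $\delta$ and
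permutations vanishes as a map $V^{\otimes m}\to V^{\otimes n}$ only if this
follows from the four defining relations.
\end{theorem}

The idea is to build, from any ribbon graph, loops in $M$ which detect it. We
begin with a class of cycles on which the operations are easy to compute.

\subsection{Figures}

For $N=2$, a \emph{figure} is a generically immersed closed oriented
$1$-manifold in $M$. Its \emph{crossings} are its double points, and to
\emph{resolve} a crossing is to smooth it according to the orientations.

For $N\ge3$, a figure consists of finitely many disjoint embedded copies of
$S^{N-1}$, called \emph{beads}, and an embedded compact oriented $1$-manifold
which ends at their south poles and starts at their north poles. The interior of
the $1$-manifold meets the beads transversely, in points lying on distinct
meridians. These points are the crossings. Replacing each bead by a variable
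meridian gives a collection of loops parametrized by a product of copies of
$S^{N-2}$. Two strands meet exactly when a meridian passes through a crossing,
and this happens transversely. To resolve a crossing, replace its bead by the
meridian through it, reconnect the two strands, and push them apart. The result
is again a figure.

In either case, each closed component of a figure $X$ defines an element of $V$,
up to sign, since each parameter belongs to a single component. Their product is
an element $[X]$ of the symmetric algebra $SV$. The bracket of two components is
the signed sum of the resolutions of the crossings between them. The cobracket
of a component is the signed sum of the resolutions of its crossings with
itself, with the two new components taken in both orders. Let $\Delta$ be the
operator on $SV$ which is the sum of $\mu$, extended as a second order operator,
and $\delta$, extended as a derivation. We normalize it so that
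$$\Delta[X]=\sum_{\text{crossings }z}\pm[X\text{ resolved at }z].$$
The relations of $\IBL$ say that $\Delta^2=0$.

\subsection{The figure of a diagram}

Fix a cobordism $\Sigma$, possibly disconnected, with numbered boundary circles.
Let $D$ be a Sullivan diagram in $\Sigma$ made of $h$ numbered chords. Its feet
divide the inputs into \emph{segments}, where an input with no feet counts as
one segment. To each segment $e$ assign a word $p_eq_e$ in two letters $a,b$, of
the form
$$p_e=x_e\,ba^{i_e}b,\qquad q_e=ba^{j_e}b\,y_e.$$
The exponents $i_e,j_e$ are all distinct and at least $3$. The letters $x_e,y_e$
are chosen so that, on crossing one foot of any chord, one passes from the
letter $a$ to the letter $b$, and on crossing its other foot one passes from $b$
to $a$.

For a subset $I\subset D$, surgery along the chords in $I$ joins the segments
into circles, and these spell a set $W_I$ of cyclic words. Because of the
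exponents, each $p_e$ and each $q_e$ occurs exactly once in $W_I$. In particular
the words in $W_I$ are distinct.

We realize $W_\emptyset$ by a figure in $M$. Each occurrence of a letter will be
an arc outside a certain region $R$, and these arcs will be disjoint. Each is
joined to the next by a \emph{passage} inside $R$.

If $N=2$, choose a $\pi_1$-injective pair of pants in $M$. Write it as a disc
$R$ with two bands $a,b$, attached in the cyclic order: end of $a$, end of $b$,
start of $b$, start of $a$. Draw the letters along the bands, and draw the
passages as straight lines in general position.

If $N\ge3$, let $R$ be one of the three summands with a ball removed. Let $a$
and $b$ be the generators of the fundamental groups of the other two summands,
and draw the letters accordingly. For each chord, put a bead on the passage at
one of its feet, using parallel copies of $\{*\}\times S^{N-1}\subset R$. Let
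the passage at its other foot run once around the factor $S^1$, crossing each
bead once. Put all the passages in general position.

In both cases the two passages at the feet of a chord have exactly one crossing
with each other, which we call the \emph{crossing of the chord}. Let $X_I$ be
the figure obtained by resolving the crossings of the chords in $I$. It spells
$W_I$. There are many other crossings, but the next lemma shows that they do not
interfere.

\begin{lemma}\label{L:rigid}
Let $I\subset J\subset D$ and $r=|J\setminus I|$. Suppose that at most $r$
successive resolutions turn $X_I$ into a figure whose components are freely
homotopic to those of $X_J$. Then these are the resolutions of the crossings of
the chords in $J\setminus I$, in some order.
\end{lemma}

\begin{proof}
Resolutions take place in $R$, so every component of the final figure spells a
cyclic word, possibly empty, in the positive letters $a,b$. These words must be
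those of $W_J$. For $N\ge3$ this follows by projecting $\pi_1(M)$ onto the free
group on $a,b$. For $N=2$ it follows because a positive word involving both
letters is not peripheral in the pair of pants, so a curve there which is
homotopic to it in $M$ is homotopic to it in the pair of pants.

Let $s$ be the permutation which takes each occurrence of a letter to the next
one. Resolving a crossing between two different passages composes $s$ with the
transposition of the two letters which precede them. Any other resolution leaves
$s$ unchanged. Say that there is a \emph{break} after a letter if its final
successor differs from its successor in $X_I$. There are at most $2r$ breaks.

Consider one of the $2r$ feet of the chords in $J\setminus I$, leading from a
segment $e$ to a segment $f$. In $W_J$, the only occurrence of $q_e$ is followed
by the letter other than $x_f$, and the only occurrence of $p_f$ is preceded by
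the letter other than $y_e$. So there must be a break inside the word $q_ep_f$
of $W_I$. These $2r$ words are disjoint. Hence each contains exactly one break,
there are no other breaks, and the resolutions are $r$ in number and act by
disjoint transpositions.

Neither $q_ex_f$ nor $y_ep_f$ occurs in $W_J$, so the break inside $q_ep_f$ lies
between $y_e$ and $x_f$. Thus the words of all the segments stay intact. A word
$q_ep_{f'}$ occurs in $W_J$ only if $f'$ follows $e$ there, so the
transpositions pair the feet just as the chords do. Since the transpositions are
disjoint, each resolution involves two passages which have not yet been altered,
and these have only one crossing with each other.
\end{proof}

\subsection{Proof of Theorem \ref{T:faithful}}

Keep the diagram $D$, and choose signs for the elements $w_I=[X_I]$. The space
$V$ is a direct sum over free homotopy classes. Let $\pi_J$ be the projection of
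$SV$ onto the summand given by the classes of the components of $X_J$. For a
chord $P\notin I$, Lemma \ref{L:rigid} gives
$$\pi_{I\cup P}\,\Delta w_I=\epsilon(I,P)\,w_{I\cup P},\qquad\epsilon(I,P)=\pm1.$$
The figure $X_D$ has no beads, and its components represent distinct nontrivial
free homotopy classes. So $w_D\ne0$, and by downward induction $w_I\ne0$ for all
$I$. Now apply the lemma with $r=2$ to $\Delta^2w_I=0$. We obtain
$$\epsilon(I,P)\,\epsilon(I\cup P,Q)=-\epsilon(I,Q)\,\epsilon(I\cup Q,P).$$
Therefore resolving the crossings of all the chords, in an order
$\sigma\in\mathbb S_h$, produces the sign $\epsilon\sgn(\sigma)$, where
$\epsilon$ does not depend on $\sigma$.

Let $\xi\in V^{\otimes m}$ and $\eta\in V^{\otimes n}$ be the tensor products of
the components of $X_\emptyset$ and of $X_D$, ordered as the inputs and outputs
of $\Sigma$, with signs chosen so that they project to $w_\emptyset$ and $w_D$.
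Let $t$ be a trivalent graph, possibly disconnected, representing a composite of
at most $h$ brackets and cobrackets, with its vertices numbered in the order in
which they are applied. Expand $t(\xi)$ one vertex at a time. A term consists of
a sequence of resolutions, together with a matching of the edges and legs of $t$
with the components that appear along the way. By Lemma \ref{L:rigid}, a term
can lie in the summand of $\eta$ only if $t$ has $h$ vertices and the sequence
is given by some order $\sigma$ on the chords.

The components which appear in that sequence are the boundary circles of the
levels in the $\sigma$-th term of \eqref{E:ap}. So the matchings are the
isomorphisms from $t$ to the dual graph of that factorization which preserve the
numberings of the vertices and legs. Let $n(t,\sigma)$ be their number. The sign
of a term can be read off after projecting to $SV$, where each step becomes the
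corresponding term of $\Delta$. It follows that the component of $t(\xi)$ in the
summand of $\eta$ is
$$\epsilon\sum_\sigma\sgn(\sigma)\,n(t,\sigma)\;\eta.$$
This is zero unless thickening $t$ gives the cobordism $\Sigma$. If it does,
regard $t$ as a function on $B_h(\Sigma)$ as in Section \ref{SS:frob}. Since
$\ell\alpha=\ap$, the sum above is the value of $t$ on $\alpha(D)$. So the
component is
\begin{equation}\label{E:detect}
\epsilon\,(\alpha^*t)(D)\;\eta.
\end{equation}

Now let $f$ be a nonzero element of the prop, with $m$ inputs and $n$ outputs.
Write $f=\sum_\Sigma f_\Sigma$, summed over the diffeomorphism types of
cobordisms with numbered boundary. Here $f_\Sigma$ lies in the tensor product,
over the components of $\Sigma$, of the corresponding parts of $\IBL$. Choose
$\Sigma$ of the greatest weight with $f_\Sigma\neq0$. By Corollary
\ref{C:embed}, applied to each component, there is a Sullivan diagram $D$ made
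of chords with $(\alpha^*f_\Sigma)(D)\ne0$. Construct $\xi$ and $\eta$ from this
$D$. The other summands of $f$ contribute nothing to the component of $f(\xi)$
in the summand of $\eta$, and by \eqref{E:detect} the contribution of $f_\Sigma$
is not zero. Hence $f(\xi)\ne0$. \qed

\appendix
\section{Signs in detail}\label{A:signs}

We construct the chains $\tau(P)$ used in Proposition \ref{P:acyclic}. Let $P$
be an oriented polygon, with its feet collapsed to vertices. Work in the
exterior algebra on its sides and diagonals, with the derivation $\partial$
which sends each of them to $1$. For a chord the two sides are identified, and
$\tau(P)$ is this single arc.

For a triangle $\theta$ with sides $x,y,z$ in counterclockwise order, put
$$\omega_\theta=x\wedge y+y\wedge z+z\wedge x.$$
This element is central and satisfies
$$\partial\omega_\theta=0,\qquad
x\wedge\omega_\theta=y\wedge\omega_\theta=z\wedge\omega_\theta=x\wedge y\wedge z.$$
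For a triangulation $T$ of $P$, put
$$\tau(T)=e\wedge\prod_{\theta\in T}\omega_\theta,$$
where $e$ is any side or diagonal in $T$. By the identities above, the choice of
$e$ does not matter. Finally, let $\tau(P)=\sum_T\tau(T)$.

\begin{lemma}\label{L:signs}
Up to sign, $\tau(T)$ is the product of all the arcs of $T$. If $P$ has at least
three feet, then
$$\partial\tau(P)=\sum_{\text{splittings}}\tau(P')\wedge\tau(P'').$$
\end{lemma}

\begin{proof}
Starting from $e$, add the triangles one at a time so that each meets the arcs
already present in a single arc $x$. Multiplication by $\omega_\theta$ then has
the effect of multiplication by $y\wedge z$, the product of the two new arcs.
This proves the first claim.

Next, $\partial\tau(T)=\prod_\theta\omega_\theta$. This is a sum of monomials,
each omitting one arc $x$ of $T$, and the monomial which omits $x$ is found by
setting $x=0$.

Suppose that $x$ is a diagonal. It divides a quadrilateral with sides
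$y,z,y',z'$, in counterclockwise order, into the triangles $(x,y,z)$ and
$(x,y',z')$. The monomial is $y\wedge z\wedge y'\wedge z'$ times the product of
the other $\omega_\theta$. The triangulation which uses the other diagonal of
the quadrilateral gives $z\wedge y'\wedge z'\wedge y$ times the same product.
These two terms cancel.

Suppose that $x$ is a side, lying in the triangle $(x,y,z)$. Split $P$ from the
vertex between $y$ and $z$ to the side $x$. The left part $P'$ is the polygon
beyond $y$, and the right part $P''$ is the polygon beyond $z$; either may be a
chord. They inherit triangulations $T'$ and $T''$, and the monomial is
$$y\wedge z\wedge\prod_{\theta\in T'\cup T''}\omega_\theta
=\tau(T')\wedge\tau(T'').$$
Each splitting, together with triangulations of its two parts, arises from
exactly one pair $(T,x)$. Summing over these pairs gives the formula.
\end{proof}

\begin{thebibliography}{CMW}

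\bibitem[AWZ]{AWZ} A. Andersson, T. Willwacher and M. \v Zivkovi\'c,
\emph{Oriented hairy graphs and moduli space of curves}, preprint, 2020.

\bibitem[Bai]{Bai} W. L. Baily, \emph{The decomposition theorem for
$V$-manifolds}, Amer. J. Math. 78 (1956), 862--888.

\bibitem[Bar]{Bar} S. Barazer, \emph{Cutting directed ribbon graphs and
recursion for volumes of the combinatorial moduli spaces}, arXiv:2112.14218.

\bibitem[Bo]{Bo} C.-F. B\"odigheimer, \emph{Configuration models for moduli
spaces of Riemann surfaces with boundary}, Abh. Math. Sem. Univ. Hamburg 76
(2006), 191--233.

\bibitem[CMW]{CMW} R. Campos, S. Merkulov and T. Willwacher, \emph{The Frobenius
properad is Koszul}, Duke Math. J. 165 (2016), 2921--2989.

\bibitem[CGP]{CGP} M. Chan, S. Galatius and S. Payne, \emph{Tropical curves,
graph complexes, and top weight cohomology of $\mathcal M_g$}, J. Amer. Math.
Soc. 34 (2021), 565--594.

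\bibitem[Ch]{Ch} M. Chas, \emph{Combinatorial Lie bialgebras of curves on
surfaces}, Topology 43 (2004), 543--568.

\bibitem[CS]{CS} M. Chas and D. Sullivan, \emph{Closed string operators in
topology leading to Lie bialgebras and higher string algebra}, in The legacy of
Niels Henrik Abel, Springer, 2004, 771--784.

\bibitem[CL]{CL} K. Cieliebak and J. Latschev, \emph{The role of string topology
in symplectic field theory}, arXiv:0706.3284.

\bibitem[CG]{CG} R. Cohen and V. Godin, \emph{A polarized view of string
topology}, in Topology, geometry and quantum field theory, Cambridge Univ.
Press, 2004, 127--154.

\bibitem[D]{D} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40
(1971), 5--57.

\bibitem[DTT]{DTT} G. C. Drummond-Cole, J. Terilla and T. Tradler,
\emph{Algebras over $\cobar(\cofrob)$}, J. Homotopy Relat. Struct. 5 (2010),
15--36.

\bibitem[GKR]{GKR} S. Galatius, A. Kupers and O. Randal-Williams,
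\emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019),
1--61.

\bibitem[Ge]{Ge} E. Getzler, \emph{Operads and moduli spaces of genus $0$
Riemann surfaces}, in The moduli space of curves, Birkh\"auser, 1995, 199--230.

\bibitem[GW]{GW} S. Giddings and S. Wolpert, \emph{A triangulation of moduli
space from light-cone string theory}, Comm. Math. Phys. 109 (1987), 177--190.

\bibitem[Go]{Go} W. Goldman, \emph{Invariant functions on Lie groups and
Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986),
263--302.

\bibitem[Har]{Har} J. Harer, \emph{The virtual cohomological dimension of the
mapping class group of an orientable surface}, Invent. Math. 84 (1986),
157--176.

\bibitem[Hat]{Hat} A. Hatcher, \emph{On triangulations of surfaces}, Topology
Appl. 40 (1991), 189--194.

\bibitem[HV]{HV} V. Hinich and A. Vaintrob, \emph{Augmented Teichm\"uller spaces
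and orbifolds}, Selecta Math. 16 (2010), 533--629.

\bibitem[HK]{HK} J. H. Hubbard and S. Koch, \emph{An analytic construction of
the Deligne--Mumford compactification of the moduli space of curves}, J.
Differential Geom. 98 (2014), 261--313.

\bibitem[M1]{M1} S. Merkulov, \emph{Prop of ribbon hypergraphs and strongly
homotopy involutive Lie bialgebras}, arXiv:1812.04913.

\bibitem[M2]{M2} S. Merkulov, \emph{From gravity to string topology},
arXiv:2201.01122.

\bibitem[MW]{MW} S. Merkulov and T. Willwacher, \emph{Props of ribbon graphs,
involutive Lie bialgebras and moduli spaces of curves}, arXiv:1511.07808.

\bibitem[Se]{Se} G. Segal, \emph{The definition of conformal field theory}, in
Topology, geometry and quantum field theory, Cambridge Univ. Press, 2004,
421--577.

\bibitem[Su]{Su} D. Sullivan, \emph{String topology: background and present
state}, arXiv:0710.4141.

\bibitem[TZ]{TZ} T. Tradler and M. Zeinalian, \emph{Algebraic string
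operations}, $K$-Theory 38 (2007), 59--82.

\bibitem[Tu]{Tu} V. Turaev, \emph{Skein quantization of Poisson algebras of
loops on surfaces}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991), 635--704.

\bibitem[V]{V} B. Vallette, \emph{A Koszul duality for props}, Trans. Amer.
Math. Soc. 359 (2007), 4865--4943.

\end{thebibliography}

\end{document}
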